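\documentclass[a4paper,oneside,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\rt}{\varnothing}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\tls}{t_{\mathrm{LS}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\artanh}{artanh}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rek}[theorem]{Remark}

\title{Cutoff for the critical Ising model on regular trees}
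\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Glauber dynamics of the Ising model on a regular tree with free boundary, at the critical temperature. We show that it exhibits cutoff, and that on a tree with $n$ vertices the mixing time is asymptotic to $\frac16\log n$ times the relaxation time. The proof combines exact asymptotics for the spectral gap and the logarithmic Sobolev constant with Talagrand's correlation inequality.
\end{abstract}

\section{Introduction}

This paper deals with the time needed by the critical Ising model on a tree to reach equilibrium. We start by recalling the model. Fix an integer $b\geq2$ and let
$$\T_h=\bigcup_{j=0}^h\{1,\ldots,b\}^j$$
be the $b$-ary tree of height $h$, with root $\rt$. The Ising measure with free boundary gives to a configuration $\sigma\in\{\pm1\}^{\T_h}$ a probability proportional to $\exp(\beta\sum\sigma_u\sigma_v)$, where the sum runs over the edges. In the \emph{Glauber dynamics}, each spin is resampled at rate one from its conditional law given all the others. We write $\trel(h)$ for the inverse of the spectral gap, and $\tmix(h,\delta)$ for the first time at which the total variation distance to equilibrium is at most $\delta$, whatever the initial configuration. There is \emph{cutoff} if $\tmix(h,\delta)\sim\tmix(h,\delta')$ as $h\to\infty$, for all $\delta,\delta'\in(0,1)$.

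Set $\theta=\tanh\beta$. Berger, Kenyon, Mossel and Peres \cite{BKMP} proved that $\trel(h)$ stays bounded if $b\theta^2<1$ and grows exponentially if $b\theta^2>1$. The same threshold governs the extremality of the free Gibbs state \cite{BRZ}. From now on we work at the critical point,
$$b\theta^2=1.$$
Determining the relaxation time in this case is Problem 1 of \cite{BKMP}. To our knowledge, the best published estimates are those of Ding, Lubetzky and Peres.

\begin{theorem*}[{\cite[Theorems 1 and 3]{DLP}}]
There are constants $c,C>0$ such that, for $h\geq1$, the relaxation time and the mixing time of the critical dynamics on $\T_h$ are at most $Ch^C$, both with free boundary and with arbitrary spins prescribed at the leaves. With free boundary,
$$\trel(h)\geq ch^2\qquad\mbox{and}\qquad\tmix(h,1/e)\geq ch\,\trel(h).$$
\end{theorem*}

The last inequality shows that $\tmix/\trel\to\infty$. This condition is necessary for cutoff but is not sufficient in general, and whether the critical dynamics has a cutoff was left unsettled. We show that it does, and we locate the cutoff.

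\begin{theorem}\label{main}
There exists a constant $\gamma=\gamma(b)\in(0,\infty)$ such that
\begin{equation}\label{eq:rel}
\trel(h)\ \underset{h\to\infty}{\sim}\ \gamma h^2.
\end{equation}
Furthermore, the dynamics exhibits cutoff: for every $\delta\in(0,1)$,
\begin{equation}\label{eq:mix}
\tmix(h,\delta)\ \underset{h\to\infty}{\sim}\ \frac16\,\trel(h)\log\#\T_h\ \sim\ \frac{\gamma\log b}{6}\,h^3.
\end{equation}
The same asymptotics hold for the mixing time from the all-plus configuration.
\end{theorem}

\begin{rek}
This contrasts with the complete graph, where cutoff disappears at the critical temperature \cite{DLPmf}. The factor $1/6$ comes from a front that climbs from the leaves to the root. Passing from subtrees of height $k$ to subtrees of height $k+1$ multiplies the relative entropy by $b$, and at height $k$ entropy is dissipated at rate $2/(\gamma k^2)$. The front thus needs a time $\sum_{k\leq h}\frac12\gamma k^2\log b$ to reach the root.
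\end{rek}

The estimate \eqref{eq:rel} is proved in Section \ref{sec:rel}, where $\gamma$ is defined through the integrated autocorrelation of the root. We do not have a closed formula for it. In Section \ref{sec:mix} we show that the logarithmic Sobolev inequality holds asymptotically with the best constant allowed by the spectral gap, which gives the upper bound in \eqref{eq:mix}. The lower bound follows the magnetization along the front, and uses both the upper bound and a correlation inequality of Talagrand \cite{Tal}. Two complements are gathered in Section \ref{sec:ext}.

\section{The relaxation time}\label{sec:rel}

\subsection{A martingale decomposition}

We write $|v|$ for the level of a vertex $v$, $\bar v$ for its parent, and $T_v$ for the subtree made of $v$ and its descendants. The root is given a ghost parent whose spin is frozen to a value $\tau\in\{+1,-1,0\}$, the value $0$ being the free case. Under the corresponding Ising measure $\mu=\mu_k^\tau$ on $\T_k$, the spins are generated from the root downwards, and $\sigma_v$ has conditional mean $\theta\sigma_{\bar v}$. We use $\ps{\cdot}{\cdot}$ and $\|\cdot\|$ for the scalar product and the norm of $L^2(\mu)$. Let $\pi_v$ be the conditional expectation given all spins but $\sigma_v$, and set
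$$L=\sum_v(I-\pi_v),\qquad P_t=e^{-tL},\qquad\E(f,g)=\ps{f}{Lg}.$$
We write $\E(f)=\E(f,f)=\sum_v\E_v(f)$, where $\E_v(f)=\|f-\pi_vf\|^2$ is the \emph{energy} of $f$ at $v$. A superscript $\tau$ is added when needed. Changing $\tau$ modifies the measure and the jump rates, hence variances, entropies and energies, by bounded factors. In particular the polynomial bound of \cite{DLP} on relaxation times holds for every $\tau$. The letters $c,C$ stand for positive constants which depend only on $b$ and on the parameters that are declared fixed.

Let $\F_v$ be generated by the spins that strictly precede $v$ in the lexicographical (depth-first) order, and put
$$\eta_v=\frac{\sigma_v-\theta\sigma_{\bar v}}{\sqrt{1-\theta^2\sigma_{\bar v}^2}},\qquad\xi_j=\theta^j\sum_{|v|=j}\eta_v.$$
Given $\F_v$, the variable $\eta_v$ has mean $0$ and variance $1$. Every function can be written as
\begin{equation}\label{eq:mart}
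f=\mu[f]+\sum_v\mu[f\eta_v\mid\F_v]\,\eta_v.
\end{equation}
Since $b\theta^2=1$, the family $\xi_0,\ldots,\xi_k$ is orthonormal. We set $\xi_j=0$ for $j>k$.

Let $Y_\ell$ be the conditional mean of $\sigma_\rt$ under $\mu^0_\ell$ given the spins of level $\ell$, and let $y_\ell=\mu_\ell^0[Y_\ell^2]$. If $Y^{(u)}$ is the analogous function of the spins of level $\ell$ in $T_u$, then
\begin{equation}\label{eq:bp}
\artanh Y^{(u)}=\sum_{w:\,\bar w=u}\artanh\big(\theta Y^{(w)}\big)\qquad\mbox{for }|u|<\ell.
\end{equation}
We will need the following estimate, which is contained in \cite{PP}:
\begin{equation}\label{eq:kol}
y_\ell\leq\frac{C}{\ell+1}.
\end{equation}
Here is a short argument in the manner of \cite{BCMR}. Given $\sigma_\rt=+1$, the posterior mean produced by a symmetric observation has equal first and second moments. Two conditionally independent observations, with posterior means $Y',Y''$ and second moments $y',y''$, combine into
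$$\frac{Y'+Y''}{1+Y'Y''}\leq(Y'+Y'')(1-Y'Y'')+(Y'Y'')^2,$$
whose mean given $\sigma_\rt=+1$ is at most $y'+y''-y'y''$. Hence $y_{\ell+1}\leq1-(1-y_\ell/b)^b\leq y_\ell-cy_\ell^2$, and \eqref{eq:kol} follows.

\begin{lemma}\label{lem:Z}
For all $\tau$, $k\geq0$ and $\ell\geq1$, there is a function $Z=\sum_{|u|\leq\ell}a_u\eta_u$, where $a_u$ is $\F_u$-measurable, such that
$$|a_u|\leq\frac{C\theta^{|u|}}{\ell-|u|+1},\qquad\|Z\|^2\leq\frac C\ell,$$
and such that for every $f$,
$$|\ps{f}{\eta_\rt-Z}|\leq C\ell^C\sqrt{\E(f)},\qquad|\ps{f^2}{\eta_\rt-Z}|\leq C\ell^C\|f\|\sqrt{\E(f)}.$$
\end{lemma}

\proof Let $Z$ and $\tilde f$ be the conditional expectations of $\eta_\rt$ and $f$ given the spins of the levels $\geq\ell$. In particular $Z=0$ if $k<\ell$. By \cite{DLP} we have $\|f-\tilde f\|^2\leq C\ell^C\E(f)$. The function $\eta_\rt-Z$ is bounded and orthogonal to $\tilde f$ and $\tilde f^2$, which gives the last two inequalities.

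Suppose that $k\geq\ell$. The function $Z$ is centered and is an affine function of $(\theta\tau+Y_\ell)/(1+\theta\tau Y_\ell)$, so that $\|Z\|^2\leq Cy_\ell$. Its coefficient $a_u$ in \eqref{eq:mart} is a bounded multiple of
$$\mu[Z\mid\F_u,\sigma_u=+1]-\mu[Z\mid\F_u,\sigma_u=-1].$$
Couple the two conditional laws so that they agree outside $T_u$ and are ordered inside. The two values of $Y^{(u)}$ are then ordered, and their difference has mean $2y_{\ell-|u|}$. Since $x\mapsto\artanh(\theta\tanh x)$ is $\theta$-Lipschitz, \eqref{eq:bp} shows that $Z$ is a $C\theta^{|u|}$-Lipschitz function of $Y^{(u)}$. We conclude by \eqref{eq:kol}. \endproof

\subsection{The autocorrelation of the root}

In this subsection and the next one, $\tau=\pm1$. For a centered function $g$ and $s\geq0$ we set
$$\|g\|_{(s)}^2=\ps{g}{(s+L)^{-1}g}=\sup_f\frac{\ps fg^2}{s\|f\|^2+\E(f)}.$$
The quantity of interest is the integrated autocorrelation on $\T_k$,
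$$R_k=\|\eta_\rt\|_{(0)}^2=\int_0^\infty\ps{\eta_\rt}{P_t\eta_\rt}\,dt,$$
which by symmetry does not depend on the sign $\tau$.

\begin{proposition}\label{prop:R}
We have $R_k\leq C(k+1)$ and, on $\T_k$, $\|\xi_0-\xi_1\|_{(0)}^2\leq C\log(k+2)$.
\end{proposition}

The proof bounds the autocorrelation in terms of its own cube. Expanding a resolvent according to the degree of the observables is a classical device, see for instance \cite{LQSY}. Define the non-increasing function $\Gamma$ and the integrals $K_p$ by
$$\Gamma(t)=\sup_k\ps{\eta_\rt}{P_t\eta_\rt}\in[0,1],\qquad K_p(s)=\int_0^\infty e^{-st}\Gamma(t)^p\,dt.$$
For a set $S$ of vertices we write $\eta_S=\prod_{w\in S}\eta_w$.

\begin{lemma}\label{lem:freeze}
Let $j\geq0$, $p\geq2$, $s>0$, and let $A$ be a set of vertices whose levels are congruent modulo $j+1$. For $a\in A$, let $W_a$ be a set of pairwise incomparable strict descendants of $a$, at distance at most $j+1$ from $a$, and let $U_a=\bigcup_{w\in W_a}T_w$. Suppose that
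$$X_a=\sum_{S\subset W_a,\ \#S\geq p}c_{a,S}\,\eta_S,$$
where $c_{a,S}$ is a function of the spins in $(\{\bar a\}\cup T_a)\setminus U_a$. Then
$$\Big\|\sum_{a\in A}X_a\Big\|_{(s)}^2\leq K_p(s)\sum_{a\in A}\|X_a\|^2.$$
\end{lemma}

\proof Set $L_a=\sum_{z\in U_a}(I-\pi_z)$ and $G_a=(s+L_a)^{-1}X_a$. Given the spins outside $U_a$, the operator $-L_a$ generates independent dynamics in the subtrees $T_w$, $w\in W_a$, each with a frozen parent. Terms with different sets $S$ therefore stay orthogonal, and the autocorrelation of $\eta_S$ is the product of those of its factors. Hence $\ps{X_a}{G_a}\leq K_p(s)\|X_a\|^2$.

Let $H_a$ be the span of the functions of the spins in $\{\bar a\}\cup T_a$ which, for at least two vertices $w\in W_a$, have mean zero given the spins outside $T_w$. Both $G_a$ and $(I-\pi_z)G_a$, for $z\in U_a$, belong to $H_a$. If $a\neq a'$ are in $A$ and $|a'|\geq|a|$, then $\{\bar a'\}\cup T_{a'}$ meets at most one of the subtrees $T_w$, $w\in W_a$. Thus the spaces $H_a$ are mutually orthogonal. Now
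$$\Big\langle f,\sum_aX_a\Big\rangle=s\Big\langle f,\sum_aG_a\Big\rangle+\sum_z\Big\langle f-\pi_zf,\sum_{a:\,z\in U_a}(I-\pi_z)G_a\Big\rangle.$$
By the Cauchy--Schwarz inequality and orthogonality, the square of this quantity is at most $(s\|f\|^2+\E(f))\sum_a\ps{X_a}{G_a}$. \endproof

\proof[Proof of Proposition \ref{prop:R}.] Set $\chi_v=\eta_v-\theta\sum_{w:\bar w=v}\eta_w$, so that $\xi_j-\xi_{j+1}=\theta^j\sum_{|v|=j}\chi_v$. We first show that for all real numbers $(\alpha_v)$ and all $s>0$,
\begin{equation}\label{eq:chi}
\Big\|\sum_v\alpha_v\chi_v\Big\|_{(s)}^2\leq C\big(1+K_3(s)\big)\sum_v\alpha_v^2+CK_2(s)\max_j\sum_{|v|=j}\alpha_v^2.
\end{equation}

\textsc{A local identity.} Say that a function $D$ is \emph{$v$-centered} if $\pi_vD=0$. If $D_v$ is $v$-centered for every $v$, then $\ps f{D_v}=\ps{f-\pi_vf}{D_v}$ and therefore
\begin{equation}\label{eq:div}
\Big\|\sum_vD_v\Big\|_{(s)}^2\leq\sum_v\|D_v\|^2.
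\end{equation}
If $v$ is a leaf, $\chi_v=\eta_v$ is $v$-centered. Otherwise $v$ has $b+1$ neighbors $w$, counting the ghost when $v=\rt$. The conditional law of $\sigma_v$ is proportional to $\prod_w(1+\theta\sigma_v\sigma_w)$, so that
$$D_v=\sigma_v\Big(1-\theta^2\sum_{\{w,w'\}}\sigma_w\sigma_{w'}\Big)\prod_w\frac1{1+\theta\sigma_v\sigma_w}$$
is $v$-centered. Here the sum is over unordered pairs of distinct neighbors. With $z_w=(\sigma_w-\theta\sigma_v)/(1-\theta^2)$ we have
$$\frac1{1+\theta\sigma_v\sigma_w}=1-\theta\sigma_vz_w,\qquad\frac{\sigma_w}{1+\theta\sigma_v\sigma_w}=z_w.$$
When $D_v$ is expanded in the variables $z_w$, the terms of degree two cancel, and those of degree at most one add up to $\sigma_v-\theta\sum_wz_w=\chi_v/\sqrt{1-\theta^2}$. Consequently $\chi_v-\sqrt{1-\theta^2}D_v$ is a fixed linear combination of terms of the following two kinds, in which $S$ is a set of children of $v$ and $Q_v$ is either $\eta_S$ or $\sigma_v\eta_S$:
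$$\mbox{(i)}\ \ Q_v\mbox{ with }\#S\geq3,\qquad\qquad\mbox{(ii)}\ \ (\sigma_{\bar v}-\theta\sigma_v)Q_v\mbox{ with }\#S\geq2.$$
The contribution of the $v$-centered terms to \eqref{eq:chi} is bounded by \eqref{eq:div}, and that of the terms (i) by Lemma \ref{lem:freeze} with $j=0$.

\textsc{The terms involving the parent.} Consider one term of kind (ii), and set $Q_v=0$ at the leaves. If $v_j$ denotes the ancestor of $v$ at distance $j$, a telescoping sum gives
\begin{equation}\label{eq:tel}
\sigma_{\bar v}-\theta\sigma_v=\sqrt{1-\theta^2}\sum_{j=1}^{|v|}\theta^{j-1}\big(\eta_{v_j}-\theta\eta_{v_{j-1}}\big)+\theta^{|v|}(\tau-\theta\sigma_\rt).
\end{equation}
Take $j\geq1$ and $i\in\{1,\ldots,b\}$. For a vertex $a$ with $i$-th child $a'$, let $\tilde Q_a$ be the sum of $\alpha_vQ_v$ over the vertices $v\in T_{a'}$ of level $|a|+j$. These terms are orthogonal, so that $\sum_a\|\tilde Q_a\|^2\leq\sum_v\alpha_v^2$. By the local identity at $a$,
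$$\eta_a-\theta\eta_{a'}=\sqrt{1-\theta^2}\,D_a+\sum_Sc_S\,\eta_S,$$
where $S$ runs over the \emph{non-empty} sets of children of $a$ other than $a'$, and the $c_S$ are bounded functions of $\sigma_{\bar a},\sigma_a,\sigma_{a'}$. Since $\tilde Q_a$ does not depend on $\sigma_a$, the product $D_a\tilde Q_a$ is $a$-centered. The function $X_a=\tilde Q_a\sum_Sc_S\eta_S$ has the form required in Lemma \ref{lem:freeze} with $p=3$, if $W_a$ consists of the children of $a$ other than $a'$ and of the vertices of $T_{a'}$ of level $|a|+j+1$. Moreover $\|X_a\|\leq C\|\tilde Q_a\|$. Splitting the levels according to their residue modulo $j+1$, we get
$$\Big\|\sum_a(\eta_a-\theta\eta_{a'})\tilde Q_a\Big\|_{(s)}^2\leq C(j+1)\big(1+K_3(s)\big)\sum_v\alpha_v^2.$$
These norms are summable over $i$ and $j$ against the weights $\theta^{j-1}$. As for the last term of \eqref{eq:tel}, Lemma \ref{lem:freeze} with $A=\{\rt\}$ and $p=2$ yields
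$$\Big\|(\tau-\theta\sigma_\rt)\sum_{|v|=j}\alpha_vQ_v\Big\|_{(s)}^2\leq CK_2(s)\sum_{|v|=j}\alpha_v^2.$$
Summing these norms with the weights $\theta^j$ completes the proof of \eqref{eq:chi}.

\textsc{A differential inequality.} For every integer $\ell\geq1$,
$$\eta_\rt=\frac1\ell\sum_{j=1}^\ell\xi_j+\sum_v\theta^{|v|}\Big(1-\frac{|v|}\ell\Big)_+\chi_v.$$
Let $t\geq1$, $s=1/t$ and $x=s(1+K_3(s))\leq2$. Jensen's inequality gives $sK_2(s)\leq x^{2/3}$. Since $e^{-\lambda t}\leq s/(s+\lambda)$, we deduce from \eqref{eq:chi} that
$$\Gamma(t)\leq\sup_ks\|\eta_\rt\|_{(s)}^2\leq C\Big(\frac1\ell+\ell x+x^{2/3}\Big).$$
Choose $\ell=\lceil x^{-1/2}\rceil$ and put $J(t)=1+\int_0^t\Gamma^3$. As $\Gamma$ is non-increasing we have $x\leq CJ(t)/t$, and so
$$\Gamma(t)\leq C\sqrt{J(t)/t}.$$
The derivative of $J^{-1/2}$ is thus at least $-Ct^{-3/2}$, whence $J(t)^{-1/2}\geq J(t_0)^{-1/2}-Ct_0^{-1/2}$ for $t\geq t_0\geq1$. On the other hand, Lemma \ref{lem:Z} gives $\Gamma(t)\leq C/\ell+C\ell^C/t$ for every $\ell$. Hence $\Gamma(t)\to0$ and $J(t_0)=o(t_0)$. Taking $t_0$ large, we find that $J$ is bounded. In other words $K_3(0)<\infty$ and $\Gamma(t)\leq Ct^{-1/2}$.

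Finally, on $\T_k$ only subtrees of height at most $k$ enter Lemma \ref{lem:freeze}. By \cite{DLP}, we may thus replace $K_2(s)$ in \eqref{eq:chi} by
$$\int_0^\infty\min\Big(1,\frac Ct,e^{-t/(k+2)^C}\Big)dt\leq C\log(k+2).$$
Let $s\to0$, and apply \eqref{eq:chi} to $\eta_\rt=\sum_v\theta^{|v|}\chi_v$ and to $\xi_0-\xi_1=\chi_\rt$. \endproof

\subsection{The constant $\gamma$}

Let $\psi_n^\tau=L^{-1}\eta_\rt$ on $\T_n$, so that $\E^\tau(\psi_n^\tau)=\ps{\psi^\tau_n}{\eta_\rt}=R_n$. We want to place copies of $\psi_n^+$ throughout a large tree, and for this we must control its energy under both signs. Set $R_n'=\max_{\tau=\pm1}\E^\tau(\psi_n^+)$.

\begin{lemma}\label{lem:sign}
For $n\geq2$ we have $R_n'\leq R_n+Cn^{5/6}$.
\end{lemma}

\proof We work on $\T_{n+1}$ with $\tau=+1$ and set $f=\psi_{n+1}^+$. Let $L'$ and $\E'$ be obtained from $L$ and $\E$ by dropping the root. Let $\Xi^\pm=\theta\sum_{|w|=1}\psi_n^\pm(\sigma_{T_w})$ and $\Xi=\Xi^{\sigma_\rt}$. Then $L'\Xi=\xi_1$ and $\E'(\Xi)=R_n$. By Proposition \ref{prop:R},
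$$\E'(f,\Xi)=\ps f{\xi_1}=R_{n+1}+O\big(\sqrt{n\log n}\big).$$
The energy of a function cannot increase when the tree is extended downwards, since this amounts to conditioning on more spins. In particular $R_n\leq R_{n+1}$, and we obtain
\begin{equation}\label{eq:close}
\E_\rt(f)+\E'(f-\Xi)=R_{n+1}-2\ps f{\xi_1}+R_n\leq Cn^{2/3}.
\end{equation}
Let $f^\pm$ be the function $f$ with the root spin set to $\pm1$, and let $\Theta=\Xi^+-\Xi^-$. We now compute under the law of the $b$ subtrees given $\sigma_\rt=+1$, which is comparable to their law given $\sigma_\rt=-1$. By \eqref{eq:close},
$$\|f^+-f^-\|^2+\E'(\Theta-f^++f^-)\leq Cn^{2/3}.$$
On $\T_n$ the operators $L^+$ and $L^-$ differ only at the root, so that $\|(L^+-L^-)\psi_n^-\|^2\leq C\E_\rt(\psi_n^-)$. This is $O(n^{2/3})$ by symmetry and \eqref{eq:close} at rank $n-1$. Hence $\|L'\Theta\|\leq Cn^{1/3}$, and
$$\E'(\Theta)=\ps{L'\Theta}{f^+-f^-}+\E'(\Theta,\Theta-f^++f^-)\leq Cn^{2/3}+Cn^{1/3}\sqrt{\E'(\Theta)}.$$
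Thus $\E^+(\psi_n^+-\psi_n^-)=\E'(\Theta)\leq Cn^{2/3}$. The same bound holds for $\E^-$, and $\E^-(\psi_n^+)\leq(\sqrt{R_n}+Cn^{1/3})^2$. \endproof

Fix $n$. On $\T_k$, and for $0\leq d\leq k-n$, define
$$\Psi_d=\theta^d\sum_{|v|=d}\psi_n^+\big((\sigma_{vu})_{u\in\T_n}\big).$$
This function only involves the levels $d,\ldots,d+n$. Its conditional mean given the levels $\leq d$ is, up to an additive constant, $R_n(1-\theta^2)^{-1/2}\theta^d\sum_{|v|=d}\sigma_v$, and this in turn differs by a constant from $R_n(\xi_0+\cdots+\xi_d)$. Therefore
\begin{equation}\label{eq:Psi}
\E(\Psi_d)\leq R_n',\qquad\ps{\Psi_d}{\xi_j}=\begin{cases}R_n&\mbox{if }j\leq d,\\O(1)&\mbox{if }d<j\leq d+n,\\0&\mbox{if }j>d+n.\end{cases}
\end{equation}
Test $\eta_\rt$ against the sum of the $\Psi_d$ over the multiples $d$ of $n+1$. The energies add up, so that
$$R_k\geq\Big\lfloor\frac{k+1}{n+1}\Big\rfloor\frac{R_n^2}{R_n'}.$$
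With $n=0$ this gives $R_k\geq ck$. Lemma \ref{lem:sign} then shows that $R_n'\sim R_n$, and so $\liminf R_k/k\geq\limsup R_n/n$. In view of Proposition \ref{prop:R} we may define
\begin{equation}\label{eq:gamma}
\kappa=\lim_{k\to\infty}\frac{R_k}k\in(0,\infty),\qquad\gamma=\frac{4\kappa}{\pi^2}.
\end{equation}

\subsection{The spectral gap}

The next result contains \eqref{eq:rel}.

\begin{proposition}\label{prop:gap}
For every $\tau$, the relaxation time on $\T_k$ is asymptotic to $\gamma k^2$. Moreover, fix $\eps>0$. For all large $k$ there is a function $F$, which changes by at most $C\theta^{|u|}$ when $\sigma_u$ is flipped, such that for both signs $\tau=\pm1$,
\begin{equation}\label{eq:F}
\Var(F)\geq1,\qquad\E(F)\leq\frac{1+\eps}{\gamma k^2}\Var(F).
\end{equation}
\end{proposition}

\proof We first take $\tau=\pm1$.

\textsc{Lower bound.} We refine the weighted sums of spins used in \cite{DLP}. Fix $n$ and let $F=\sum_d\sin(\frac{\pi d}{2k})\Psi_d$, where $d\leq k-n$ runs over the multiples of $n+1$. The bound on the increments of $F$ is clear. By \eqref{eq:Psi}, as $k\to\infty$,
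$$\E(F)\leq\frac{R_n'}{n+1}\,\frac k2+O(1),\qquad\ps F{\xi_j}=\frac{R_n}{n+1}\,\frac{2k}\pi\cos\Big(\frac{\pi j}{2k}\Big)+O(1).$$
Since $\Var(F)\geq\sum_j\ps F{\xi_j}^2$, we get \eqref{eq:F} provided that $n$ is large enough.

\textsc{Upper bound.} Let $\eps\in(0,1)$ and choose $n$ such that $R_n^2/R_n'\geq w:=(1-\eps)\kappa(n+1)$. Cut $\{0,\ldots,k\}$ into consecutive blocks $B_i$ of $n+1$ levels, the last one being possibly shorter. Given $f$, let $E_i$ be its energy on the levels of $B_i$, and set
$$x_j^2=\sum_{|v|=j}\big\|\mu[f\eta_v\mid\F_v]\big\|^2,\qquad\mbox{so that}\quad\Var(f)=\sum_jx_j^2.$$
For $|v|=j$, view $f_v=\mu[f\mid\F_v,\sigma_{T_v}]$ as a function on $T_v$, with ghost spin $\sigma_{\bar v}$. Then $\mu[f\eta_v\mid\F_v]=\E^{\sigma_{\bar v}}(f_v,\psi_{k-j}^{\sigma_{\bar v}})$. By Jensen's inequality, the mean energy of $f_v$ at a vertex of $T_v$ is at most that of $f$. Denote by $w_{ij}$ the energy of $\psi_{k-j}^\tau$ on the levels of $B_i-j$, which does not depend on the sign. The Cauchy--Schwarz inequality in each block, followed by Minkowski's inequality, gives
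$$x_j\leq\sum_i\sqrt{w_{ij}E_i}.$$
Suppose that $B_i$ has $n+1$ levels and starts at a level $j+d\geq j$. Then $R_n=\E(\Psi_d,\psi_{k-j}^\tau)\leq\sqrt{R_n'w_{ij}}$, so that $w_{ij}\geq w$. There are at least $\frac{k-j}{n+1}-2$ such blocks. Moreover $\sum_iw_{ij}=R_{k-j}\leq\kappa(k-j)+\eps\kappa k$ for $k$ large, uniformly in $j$. After subtracting $w$ from each of these blocks, the remaining total is thus at most $3\eps\kappa k$. Setting $e_l=\sqrt{E_i/(n+1)}$ for $l\in B_i$, we arrive at
$$x_j\leq\sqrt\kappa\sum_{l=j}^ke_l+\sqrt{3\eps\kappa k\,\E(f)},\qquad\sum_le_l^2\leq\E(f).$$
The matrix $(\mathbf 1_{j\leq l})_{0\leq j,l\leq k}$ has Euclidean operator norm $(2\sin\frac\pi{4k+6})^{-1}\sim2k/\pi$. Hence
$$\Var(f)\leq\kappa k^2\Big(\frac2\pi+\sqrt{3\eps}+o(1)\Big)^2\E(f),$$
as required.

\textsc{Free boundary.} Let $\tau=0$. For the lower bound, place the function $F$ of $\T_{k-1}$ on the subtree of a child of the root and condition on $\sigma_\rt$. For the upper bound, write $\Var(f)=\ps f{\sigma_\rt}^2+\mu[\Var(f\mid\sigma_\rt)]$. The second term is at most $(\gamma+o(1))k^2\E(f)$ by tensorization. The first one is a constant multiple of $\ps f{\eta_\rt}^2$ computed with $\tau=+1$, so it is at most $Ck\,\E(f)$. \endproof

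\section{The mixing time}\label{sec:mix}

\subsection{The logarithmic Sobolev constant}

Write $\Ent(g)=\mu[g\log g]-\mu[g]\log\mu[g]$. Let $\tls(k)$ be the smallest constant such that $\Ent(f^2)\leq\tls(k)\,\E(f)$ for all $f$, on $\T_k$ with $\tau=\pm1$. We recall two facts that hold for every finite reversible chain \cite[Lemma 3.1 and Theorem 3.5]{DS}. The constant $\tls$ is at least twice the relaxation time, and
\begin{equation}\label{eq:hyper}
\|P_s\|_{2\to q}\leq1\qquad\mbox{whenever }2\leq q\leq1+e^{4s/\tls}.
\end{equation}

\begin{proposition}\label{prop:LS}
We have $\tls(k)\sim2\gamma k^2$ as $k\to\infty$.
\end{proposition}

The general comparison with the spectral gap on trees \cite[Theorem 5.7]{MSW} loses a factor of order $k$. In the spirit of Rothaus's alternative \cite{Rot}, we show instead that a constant which is substantially larger than twice the relaxation time can hardly grow with the height.

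Fix $\gamma'>2\gamma$ and let $N$ be large. We prove by induction on $k\leq N$ that
\begin{equation}\label{eq:ind}
\tls(k)\leq\gamma'N^2+k\sqrt N.
\end{equation}
The case $k=0$ is clear, and the case $k=N$ implies the proposition. Assume that \eqref{eq:ind} holds for all heights smaller than $k$, and set
$$A=\gamma'N^2+(k-1)\sqrt N,\qquad\Delta(f)=(A+\sqrt N)\,\E(f)-\Ent(f^2).$$
On trees of height smaller than $k$, the deficit $\Delta$ is non-negative. It also controls small biases of the root.

\begin{lemma}\label{lem:def}
On a tree of height smaller than $k$ with $\tau=\pm1$, if $f\geq0$, $\|f\|=1$ and $|a|\leq N^{-4}$, then
$$a\ps{f^2}{\eta_\rt}\leq\Delta(f)+Ca^2/N.$$
\end{lemma}

\proof By Proposition \ref{prop:gap} and the choice of $\gamma'$, the spectral gap is at least $(2+c)/A$. We can thus define the centered function
$$\psi=(AL-2)^{-1}\eta_\rt=\frac1A\int_0^\infty e^{2t/A}P_t\eta_\rt\,dt.$$
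Proposition \ref{prop:R} gives $\ps\psi{\eta_\rt}\leq CA^{-1}\|\eta_\rt\|_{(0)}^2\leq C/N$. By the induction hypothesis and \eqref{eq:hyper}, we have $\|P_A\|_{2\to4}\leq1$. Hence $\|P_t\eta_\rt\|_4\leq Ce^{-(2+c)t/A}$ and $\|\psi\|_4\leq C$.

Let $\Phi(x)=x^2\log x^2-x^2+1$, so that $\Ent(u^2)=\mu[\Phi(u)]-\Phi(\|u\|)$ and $0\leq\Phi(x)\leq(x^2-1)^2$. We have $\Phi(1+x)=2x^2+\omega(x)$, where $|\omega'(x)|\leq C|x|^{3/2}$ for all real $x$. Set $g=f-1$ and $u=f-a\psi$. Then $\|g\|\leq2$ and $\|u\|^2=1-2a\ps g\psi+a^2\|\psi\|^2$. By H\"older's inequality,
$$\big|\mu[\omega(g-a\psi)-\omega(g)]\big|+\Phi(\|u\|)\leq C|a|\,\|g\|^{3/2}+C|a|^{5/2}.$$
Expanding the inequality $A\E(u)-\Ent(u^2)\geq0$, we get
$$2a\ps g{\eta_\rt}\leq A\E(f)-\Ent(f^2)+a^2\ps\psi{\eta_\rt}+C|a|\,\|g\|^{3/2}+C|a|^{5/2}.$$
Since $\ps{f^2}{\eta_\rt}=2\ps g{\eta_\rt}+O(\|g\|^2)$, the left-hand side may be replaced by $a\ps{f^2}{\eta_\rt}$. Finally $\|g\|^2=2(1-\mu[f])\leq2\Var(f)\leq CN^2\E(f)$, and Young's inequality gives $C|a|\,\|g\|^{3/2}\leq\E(f)+Ca^4N^6$. The result follows because $|a|\leq N^{-4}$. \endproof

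\proof[Proof of Proposition \ref{prop:LS}.] Suppose that \eqref{eq:ind} fails at height $k$. There is then $f\geq0$ with $\|f\|=1$ and $\Ent(f^2)>(A+\sqrt N)\E(f)$. Let $\nu=f^2\mu$. For each vertex $v$, let $f_v$ be the square root of the density of $\nu(\sigma_{T_v}\in\cdot\mid\F_v)$ with respect to $\mu(\sigma_{T_v}\in\cdot\mid\F_v)$. Put
$$m_v=\nu[\eta_v\mid\F_v],\qquad x_j^2=\sum_{|v|=j}\nu[m_v^2],\qquad\Delta_j=\sum_{|v|=j}\nu[\Delta(f_v)],$$
empty sums being zero. The relative entropy $h_v$ of the law of $\sigma_v$ given $\F_v$ satisfies $cm_v^2\leq h_v\leq m_v^2$. The chain rule for entropy and the triangle inequality in $L^2$ give respectively
$$\sum_{|v|=j}\nu[\Ent(f_v^2)]=\sum_{|u|\geq j}\nu[h_u],\qquad\sum_{|v|=j}\nu[\E(f_v)]\leq\E(f).$$
In particular $\Ent(f^2)\leq x_0^2+A\E(f)$, by the induction hypothesis. Our assumption on $f$ therefore implies
\begin{equation}\label{eq:contra}
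x_0^2>\sqrt N\,\E(f),\qquad x_j\leq CNx_0,\qquad\Delta_j\leq\sum_{i<j}x_i^2.
\end{equation}

Let $j_0$ be the least integer with $\theta^{j_0}\leq N^{-5}$, and let $\ell\geq2j_0$. Define
$$s_{v,j}=\theta^j\sum_u\nu\big[|m_u|\,\big|\,\F_v\big],\qquad\Delta_{v,j}=\sum_u\nu[\Delta(f_u)\mid\F_v],$$
where $u$ runs over the descendants of $v$ at distance $j$. Lemma \ref{lem:Z}, applied to $f_v$ in $T_v$, yields
$$|m_v|\leq C\sum_{j=0}^\ell\frac{s_{v,j}}{\ell-j+1}+C\ell^C\sqrt{\E(f_v)}.$$
For $j<j_0$ we just use $s_{v,j}^2\leq\sum_u\nu[m_u^2\mid\F_v]$. For $j\geq j_0$ we apply Lemma \ref{lem:def} to each $f_u$, with $a=\pm\theta^j\lambda$ and $0<\lambda\leq N$. This gives $s_{v,j}\leq\Delta_{v,j}/\lambda+C\lambda/N$, and so $s_{v,j}\leq C\sqrt{\Delta_{v,j}/N}$ provided that $\Delta_{v,j}\leq N$. If instead $\Delta_{v,j}>N$, then $|m_v|\leq C\sqrt{\Delta_{v,j}/N}$ because $m_v$ is bounded. In all cases,
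$$|m_v|\leq\frac C\ell\sum_{j<j_0}s_{v,j}+C\sum_{j=j_0}^\ell\sqrt{\Delta_{v,j}/N}+C\ell^C\sqrt{\E(f_v)}.$$
Minkowski's inequality turns this into
$$x_i\leq\frac C\ell\sum_{j<j_0}x_{i+j}+C\sum_{j=j_0}^\ell\sqrt{\Delta_{i+j}/N}+C\ell^C\sqrt{\E(f)}.$$
Take for $\ell$ a large constant multiple of $j_0$, so that $\ell=O(\log N)$, and set $X_p=\max_{i\leq p\ell}x_i$. For $N$ large and $p\leq\log^2N$, the last display and \eqref{eq:contra} give
$$X_p\leq\frac12X_{p+1}+C\ell^CN^{-1/4}x_0.$$
Iterating, we obtain $x_0\leq C\big(2^{-\log^2N}N+\ell^CN^{-1/4}\big)x_0$. Since $x_0>0$, this is impossible once $N$ exceeds a threshold that does not depend on $k$. \endproof

\subsection{A correlation inequality}

We will freely use the standard monotonicity properties of ferromagnetic Ising measures. Increasing functions are positively correlated (FKG inequality), also conditionally on some of the spins. Moreover $P_t$, as well as conditional expectation given some of the spins, preserves increasing functions. We also need the following quantitative statement, in which $\varphi(x)=x/\log(e/x)$.

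\begin{theorem*}[Talagrand \cite{Tal}, in the functional form of {\cite[Section 2]{KMS}}]
There is a universal $c>0$ such that, if $(\omega_i)$ is uniform on $\{\pm1\}^n$ and $f,g:\{\pm1\}^n\to[0,1]$ are increasing, then
$$\Cov(f,g)\geq c\,\varphi\Big(\sum_i\Cov(f,\omega_i)\Cov(g,\omega_i)\Big).$$
\end{theorem*}

For a vertex $v$, define the weighted magnetization
$$M_v=\sum_{u\in T_v}\theta^{|u|-|v|}\sigma_u.$$

\begin{lemma}\label{lem:up}
Consider $\mu_{h'}^\tau$ with $h'\leq h$ and $h$ large, and a vertex $v\in\T_{h'}$. If $G$ is increasing, $|G|\leq e^{h^4}$ and $\Cov(G,M_v)\geq e^{-h^4}$, then
$$\Cov(G,\sigma_v)\geq h^{-C}\Cov(G,M_v).$$
\end{lemma}

\proof Replacing $G$ by a conditional expectation, we may assume that it depends only on the spins of $T_v$. We count levels from $v$ and denote by $k$ the height of $T_v$. Set $r_v=\mu[\sigma_v]\in[-\theta,\theta]$, and $r_u=\theta\sigma_{\bar u}$ for $u\neq v$. The spins of $T_v$ can be built from independent uniform variables $U_u\in[0,1]$ by declaring that $\sigma_u=+1$ if and only if $U_u>(1-r_u)/2$. They are then increasing functions of the binary digits of the $U_u$. The first digit $\omega_u=\operatorname{sign}(U_u-\frac12)$ has conditional mean $(\sigma_u-r_u)/(1+|r_u|)$ given all the spins, and $|r_u|$ is deterministic. Hence $I_u(G):=\Cov(G,\sigma_u-r_u)$ is non-negative and lies between $\Cov(G,\omega_u)$ and $2\Cov(G,\omega_u)$. Expanding $M_v$ in the variables $\sigma_u-r_u$, we find
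\begin{equation}\label{eq:GM}
\Cov(G,M_v)=\sum_u(k-|u|+1)\,\theta^{|u|}I_u(G).
\end{equation}

Let $\hat Y_j$ be the conditional mean of $\sigma_v$ given the spins of level $j$ of $T_v$. It is increasing, and the conditional FKG inequality gives $\Cov(G,\sigma_v)\geq\Cov(G,\hat Y_j)$. We claim that
\begin{equation}\label{eq:inf}
I_u(\hat Y_j)\geq c\,\theta^j(j+1)^{-C}\qquad\mbox{if }|u|=j.
\end{equation}
This is clear for $j=0$. For $j\geq1$, let a subscript $\pm$ indicate that $\sigma_u$ is set to $\pm1$. Then $I_u(\hat Y_j)$ is $(1-\theta^2)/2$ times the mean of $\hat Y_{j,+}-\hat Y_{j,-}$. With the notation of \eqref{eq:bp} for the level $j$, this difference is at least $c(Y_+^{(v)}-Y_-^{(v)})$. If $w$ is a strict ancestor of $u$ in $T_v$ and $w'$ is its child in the direction of $u$, then $Y^{(w)}=(z+\theta Y^{(w')})/(1+\theta zY^{(w')})$. Here $z$ collects the contributions of the other children, and $|z|\leq\tanh(b\beta)<1$. Therefore
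\begin{align*}
\frac{Y_+^{(w)}-Y_-^{(w)}}{Y_+^{(w')}-Y_-^{(w')}}&=\frac{\theta(1-z^2)}{(1+\theta zY_+^{(w')})(1+\theta zY_-^{(w')})}\\
&\geq\theta\exp\Big(-C\big(z^2+(Y_+^{(w')})^2+(Y_-^{(w')})^2\big)\Big).
\end{align*}
Fixing one spin changes the measure by a bounded factor, so by \eqref{eq:kol} the three squares have mean at most $C/(j-|w|)$. Multiplying over $w$ and using Jensen's inequality proves \eqref{eq:inf}.

Let $\hat Y$ be the average of $\hat Y_0,\ldots,\hat Y_k$. By \eqref{eq:GM} and \eqref{eq:inf}, $\sum_uI_u(G)I_u(\hat Y)\geq h^{-C}\Cov(G,M_v)$. Talagrand's inequality extends to infinitely many digits by martingale convergence. We apply it to $G$ and $\hat Y$, rescaled so as to take values in $[0,1]$, and keep only the digits $\omega_u$ in the sum. By our assumptions on $G$, the logarithm in $\varphi$ is $O(h^4)$. Thus $\Cov(G,\sigma_v)\geq\Cov(G,\hat Y)\geq h^{-C}\Cov(G,M_v)$. \endproof

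\subsection{Proof of Theorem \ref{main}}

It remains to prove \eqref{eq:mix}. Write $t_*=\frac16\gamma h^3\log b$. Fix $\eps\in(0,1)$ and an integer $m\geq2$. We follow the front through $m$ stages. Set $d=\lfloor(h-1)/m\rfloor$ and, for $0\leq i\leq m$,
$$k_i=id,\qquad s_i=\frac{1+\eps}2\,\gamma k_i^2\,d\log b,\qquad t_i=s_1+\cdots+s_i.$$
As $h\to\infty$ we have
\begin{equation}\label{eq:times}
t_i\geq\big((i/m)^3+o(1)\big)t_*,\qquad t_m\leq(1+\eps)(1+1/m)^2\,t_*.
\end{equation}
We will use the following elementary comparison. Suppose that two chains on the same finite set have jump rates $q\leq\tilde q$, and that the total jump rates from any state differ by at most $\lambda$. Then the generators satisfy $Q\leq\tilde Q+\lambda I$ entrywise, and since their off-diagonal entries are non-negative,
\begin{equation}\label{eq:comp}
P_t(\sigma,\sigma')\leq e^{\lambda t}\tilde P_t(\sigma,\sigma').
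\end{equation}

\proof[Proof of \eqref{eq:mix}.] \textsc{Upper bound.} Let $r=1+e^{2\beta(b+1)}$, so that an update flips a spin with probability at least $1/r$. Define
$$\Lambda(k,t)=\max\ \log\Big\|\frac{P_t(\sigma,\cdot)}{\mu_k^\tau}\Big\|,$$
where the maximum is over $\tau=\pm1$, over the initial configuration $\sigma$, and over the two dynamics on $\T_k$ in which the root is updated at rate $1$ or at rate $r$. Both are reversible and satisfy the logarithmic Sobolev inequality with constant $\tls(k)$.

Let $g$ be a probability density, $q=1+e^{4s/\tls(k)}$ and $q'=q/(q-1)$. The dual form of \eqref{eq:hyper} and interpolation give $\|P_sg\|\leq\|g\|_{q'}\leq\|g\|^{2/q}$. Hence
\begin{equation}\label{eq:decay}
\Lambda(k,t+s)\leq2e^{-4s/\tls(k)}\Lambda(k,t).
\end{equation}
Next, we claim that for every $l\geq1$,
\begin{equation}\label{eq:split}
\Lambda(k+l,t)\leq b^l\big(\Lambda(k,t)+C(1+t)\big).
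\end{equation}
Indeed, consider the following product chain on $\T_{k+l}$. The spins of the levels $<l$ flip independently at rate $r$. Each subtree rooted at level $l$ evolves on its own, with a ghost spin $+1$ and with its root updated at rate $r$. The jump rates of this chain dominate the original ones, and \eqref{eq:comp} holds with $\lambda\leq Cb^l$. Its stationary measure is at most $e^{Cb^l}\mu_{k+l}^\tau$. Since the $L^2$ norm of a product density is the product of the norms, \eqref{eq:split} follows. The argument also applies with the free dynamics on the left-hand side.

For $h$ large, Proposition \ref{prop:LS} gives $e^{-4s_i/\tls(k_i)}\leq b^{-d}$ for $1\leq i\leq m$. Combining \eqref{eq:decay} and \eqref{eq:split}, we get $\Lambda(k_i,t_i)\leq2\Lambda(k_{i-1},t_{i-1})+C(1+t_{i-1})$, and so
\begin{equation}\label{eq:front}
\Lambda(k_i,t_i)\leq Ch^3,\qquad0\leq i\leq m.
\end{equation}
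As $1\leq h-k_m\leq m$, one more application of \eqref{eq:split} shows that, for the free dynamics on $\T_h$, the density at time $t_m$ has norm at most $e^{Ch^3}$. This dynamics satisfies a logarithmic Sobolev inequality with constant $Ch^2$. The argument leading to \eqref{eq:decay} thus gives
\begin{equation}\label{eq:L2}
\max_\sigma\Big\|\frac{P_t(\sigma,\cdot)}{\mu_h^0}-1\Big\|\ \underset{h\to\infty}{\longrightarrow}\ 0\qquad\mbox{for }t=t_m+h^2\log^2h.
\end{equation}
Since $\eps$ and $m$ are arbitrary, \eqref{eq:times} yields $\tmix(h,\delta)\leq(1+o(1))t_*$.

\medskip
\textsc{Lower bound.} We take $\eps$ so small and $m$ so large that
$$\rho:=2\eps+\frac{9+6\log m}m<\frac1{10},$$
and set $h'=h-\lceil5\rho h\rceil$. We first study the dynamics on $\T_{h'}$ with $\tau=-1$, started from the all-plus configuration $\mathbf 1$. By reversibility its density at time $t$ is $g_t(\sigma)=P_t(\sigma,\mathbf 1)/\mu(\mathbf 1)$, which is an increasing function. For a vertex $v$ at distance $k$ from the leaves, put
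$$B(k,t)=\Cov(g_t,M_v).$$
By symmetry this does not depend on the choice of $v$. Since $\Cov(g_t,\sigma_u)\geq0$ for every $u$,
\begin{equation}\label{eq:gain}
B(k+d,t)\geq b^{d/2}B(k,t).
\end{equation}

Now let $i\geq1$ with $k_i\leq h'$, and let $v$ be at distance $k_i$ from the leaves. Place on $T_v$ the function $F$ of Proposition \ref{prop:gap}. Conditioning on $\sigma_{\bar v}$ shows that it still satisfies \eqref{eq:F}, with $k=k_i$. Both $CM_v+F$ and $CM_v-F$ are increasing, so $\Cov(P_s(CM_v+F),CM_v-F)\geq0$. The cross terms cancel by reversibility. Using Jensen's inequality for the spectral measure of $F$, we get
$$C^2\Cov(P_sM_v,M_v)\geq\Cov(P_sF,F)\geq\exp\Big(-\frac{(1+\eps)s}{\gamma k_i^2}\Big).$$
For $s\leq t_m$ the right-hand side is at least $e^{-Ch}$, so Lemma \ref{lem:up} applies to $P_sM_v$. The FKG inequality conditionally on $\sigma_v$ then gives
\begin{align}
B(k_i,t+s)=\Cov(g_t,P_sM_v)&\geq\Cov(g_t,\sigma_v)\Cov(P_sM_v,\sigma_v)\nonumber\\
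&\geq h^{-C}\exp\Big(-\frac{(1+\eps)s}{\gamma k_i^2}\Big)\Cov(g_t,\sigma_v).\label{eq:loss}
\end{align}
To iterate this bound we need to go back from $B$ to the bias of $\sigma_v$. We claim that
\begin{equation}\label{eq:back}
\Cov(g_{t_i},\sigma_v)\geq h^{-C}B(k_i,t_i)\qquad\mbox{provided that }B(k_i,t_i)\geq e^{-h^2}.
\end{equation}
This is where the upper bound is used. Modify the dynamics by updating $v$ at rate $r$, as if its parent had spin $+1$. The subtree $T_v$ then evolves on its own. By \eqref{eq:comp} and \eqref{eq:front}, the marginal density $G=\mu[g_{t_i}\mid\sigma_{T_v}]$ satisfies $\|G\|\leq e^{Ch^3}$. The truncation $G'=\min(G,e^{h^4})$ therefore obeys
$$|\Cov(G-G',M_v)|\leq2\|M_v\|_\infty\|G\|^2e^{-h^4}\leq e^{-h^4/2}.$$
Both $G'$ and $G-G'$ are increasing. Hence $\Cov(G,\sigma_v)\geq\Cov(G',\sigma_v)$, and \eqref{eq:back} follows from Lemma \ref{lem:up} applied to $G'$.

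Since $\Cov(g_0,\sigma_v)=1-\mu[\sigma_v]\geq1$, inequality \eqref{eq:loss} with $t=0$ gives $B(k_1,t_1)\geq h^{-C}b^{-2d}$. Note that $(1+\eps)^2(1+1/i)^2\leq1+3\eps+12/i$. Using \eqref{eq:gain}, then \eqref{eq:loss} with $s=s_{i+1}$, and then \eqref{eq:back}, we obtain inductively
$$B(k_{i+1},t_{i+1})\geq h^{-C}\,b^{-(3\eps+12/i)d/2}\,B(k_i,t_i)$$
as long as $k_{i+1}\leq h'$. All these quantities are at least $e^{-Ch}$, so the proviso in \eqref{eq:back} is met at every step. By the choice of $\rho$, for $h$ large and $v$ at distance $k_i\leq h'$ from the leaves,
$$\Cov(g_{t_i},\sigma_v)\geq b^{-\rho h}.$$
Take $i=\lfloor(1-9\rho)m\rfloor\geq1$. Then $|v|=h'-k_i\geq3\rho h$ and $\mu[\sigma_v]=-\theta^{|v|+1}\geq-b^{-3\rho h/2}$. The mean of $\sigma_v$ at time $t_i$ is thus at least $b^{-2\rho h}$.

We finish with a second moment argument on the free tree $\T_h$. Pick one vertex at distance $k_i$ from the leaves in each of the $n=b^{h-h'}\geq b^{5\rho h}$ subtrees of height $h'$, and let $S$ be the average of these $n$ spins. Under $\mu_h^0$, two spins at distance $l$ have correlation $\theta^l$, so $S$ has mean $0$ and variance at most $(h+1)/n$. On the other hand, the dynamics started from $\mathbf 1$ stochastically dominates the one in which the spins of the levels $<h-h'$ are frozen to $-1$. The latter consists of $n$ independent copies of the chain just studied, and under it $S$ has, at time $t_i$, mean at least $b^{-2\rho h}$ and variance at most $1/n$. By Chebyshev's inequality, the probability of the increasing event $\{S\geq\frac12b^{-2\rho h}\}$ tends to $0$ at equilibrium, and to $1$ at time $t_i$ for the free dynamics started from $\mathbf 1$. By \eqref{eq:times}, the mixing time from $\mathbf 1$ is at least
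$$\big((1-9\rho-1/m)^3+o(1)\big)\,t_*$$
for every $\delta\in(0,1)$. Letting $\eps\to0$ and $m\to\infty$ completes the proof. \endproof

\section{Extensions}\label{sec:ext}

The preceding arguments also settle the $L^p$ mixing times and the logarithmic Sobolev constant of the free dynamics. Set $d_p(t)=\max_\sigma\|P_t(\sigma,\cdot)/\mu_h^0-1\|_p$ and recall that $t_*=\frac16\gamma h^3\log b$.

\begin{theorem}
For the critical dynamics on $\T_h$ with free boundary, as $h\to\infty$:
\begin{itemize}
\item for every $p\in(1,\infty)$ and $\eps\in(0,1)$, we have $d_p((1-\eps)t_*)\to\infty$ and $d_p((1+\eps)t_*)\to0$;
\item the best constant in the logarithmic Sobolev inequality is asymptotic to $2\,\trel(h)$.
\end{itemize}
\end{theorem}

\proof \textsc{Distance in $L^p$.} At time $(1-\eps)t_*$, the chain started from $\mathbf 1$ puts mass $1-o(1)$ on a set of equilibrium measure $o(1)$. By H\"older's inequality, $d_p$ tends to infinity. For the other limit, \eqref{eq:hyper} gives $d_p(t+s)\leq d_2(t)$ for some $s=O(h^2)$, and we apply \eqref{eq:L2}.

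\textsc{Logarithmic Sobolev constant.} In the inductive step of Proposition \ref{prop:LS}, the induction hypothesis and Lemma \ref{lem:def} are only applied to proper subtrees, whose ghost spin is $\pm1$. At the root we only used Lemma \ref{lem:Z}, which holds for $\tau=0$ too. The bound \eqref{eq:ind} is therefore valid with free boundary. The matching lower bound is the general inequality $\tls\geq2\trel$. \endproof

\end{document}
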